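# Threefold flips exist in characteristics two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that flips of $\mathbb Q$-factorial dlt threefolds exist over an algebraically closed field of any positive characteristic. We also prove that klt threefolds with effective log canonical class have log minimal models. Both statements were previously known in characteristic $p\ge5$. We factor a pl-flip into an extraction, known flips, a contraction and at most one further pl-flip, and we show that this recursion stops.

## 1. Introduction

All varieties are quasi-projective over an algebraically closed field of characteristic $p>0$.

Chen and Hacon [CH] factored complex terminal threefold flips into simpler birational maps. They suggested that flips in characteristic $p$ might be constructed in this way, using extractions and Keel's contraction theorem [Ke].

Hacon and Xu [HX] later constructed threefold flips for $p>5$ and standard coefficients. Birkar [Bi2] removed the condition on the coefficients, and Hacon and Witaszek [HW2] reached $p=5$. For $p=2,3$, flips were known in special situations: when the boundary surface is relatively $F$-regular, over a $\mathbb Q$-factorial threefold with the exceptional locus in the reduced boundary, and in dlt degenerations over a curve [HW1]. Recent work such as [BWX] still records $p>3$ as the range of the threefold minimal model program.

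We remove the restriction on $p$ for flips, and for minimal models in the effective case.

**Theorem A.** *Let $(X,\Delta)$ be a $\mathbb Q$-factorial dlt threefold. Let $f\colon X\to Z$ be a flipping contraction: a small projective birational contraction with $\rho(X/Z)=1$ and $-(K_X+\Delta)$ ample over $Z$. Then the flip of $f$ exists.*

**Theorem B.** *Let $(X,\Delta)$ be a klt threefold with rational boundary, projective over a variety $Z$. If $K_X+\Delta$ is numerically equivalent over $Z$ to an effective $\mathbb Q$-divisor, then $(X,\Delta)$ has a $\mathbb Q$-factorial log minimal model over $Z$.*

*In particular, every smooth projective threefold of non-negative Kodaira dimension is birational to a projective $\mathbb Q$-factorial terminal threefold with nef canonical divisor.*

Both theorems are new for $p=2$ and $p=3$. We make no claim about the general base point free theorem or the existence of Mori fibre spaces. The core of the paper is the following case.

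**Theorem C.** *Theorem A holds when $\Delta=S+B$ is a rational plt boundary, $S=\lfloor\Delta\rfloor$ is prime, and $-S$ is $f$-ample.*

### Method

We lift a complement from $S$, extract one of its lc places, and play the two-ray game. This scheme comes from Shokurov [Sh] and Hacon–Witaszek [HW2]. Every step of the game can be performed except possibly one, which is again a pl-flip. For $p=5$ that flip can be arranged to be $F$-regular, but the argument does not extend to smaller $p$ (see [HW2, §1.1]).

We instead repeat the construction. To a pl-flipping contraction we attach a number $Q>0$, built from a relative version of the normalized volume [Li] of a Kollár component on $S$. For contractions without a flip we prove three new facts.

- $Q$ is bounded above by a constant times the degree $\chi\le 1$ of a log Fano curve (§4).
- A complement whose index is controlled by $\chi$ lifts from $S$, without any $F$-regularity or normality assumption on $S$ (§5).
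- Passing to the next contraction multiplies $Q$ by a definite factor greater than $1$ (§7).

Together these rule out an infinite recursion.

## 2. Results we use

We write $a(F;X,\Delta)$ for the log discrepancy and $S^\nu$ for the normalization. The following results hold for every $p>0$.

**(T1) Resolution and surfaces.** Threefolds have log resolutions [CP]. We use the minimal model theory of surfaces, including inversion of adjunction. We also use connectedness [Ta, Theorem 5.2]: if $\Theta\geq0$ and $-(K+\Theta)$ is nef and big over the base of a contraction of a surface, then the non-klt locus is connected in each fibre.

**(T2) Local structure** [Ko, §3.3]. Let $(U,\Gamma+\Delta)$ be a plt surface germ at a point $z$ of the reduced curve $\Gamma$. Then $\Gamma$ is regular. There is an integer $l\ge 1$ such that $l$ times any Weil divisor is Cartier, and the different has coefficient $1-1/l+(\Delta\cdot\Gamma)_z$ at $z$.

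If an lc surface germ has two reduced boundary branches, then they are regular and there is no other boundary. On a resolution they are joined by a possibly empty chain of projective lines. These statements also apply at codimension two points of threefolds.

**(T3)** [HW1, Theorems 1.1, 1.2, Corollary 1.5]. Let $X$ be a $\mathbb Q$-factorial threefold and $S$ a prime divisor.

1. If $(X,S+B)$ is plt, then $S^\nu\to S$ is a universal homeomorphism.
2. $(X,S+B)$ is plt near $S$ if and only if its different on $S^\nu$ is klt.
3. Let $(W,\Delta)$ be $\mathbb Q$-factorial dlt, projective and birational over $X$, with exceptional locus in $\lfloor\Delta\rfloor$. Then a $(K_W+\Delta)$-MMP over $X$ exists and terminates.

**(T4) Keel's theorem** ([Ke]; [CT] for the relative form). A relatively nef line bundle is relatively semiample if its restriction to its exceptional locus is. The exceptional locus is the closure of the union of the subvarieties on which the bundle is not relatively big.

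**(T5) Pl-contractions** [HW1, §2.2]. Let $(X,\Delta)$ be a $\mathbb Q$-factorial dlt threefold, projective over $Z$, with $K_X+\Delta$ pseudo-effective over $Z$. Let $R$ be a $(K_X+\Delta)$-negative extremal ray with $F\cdot R<0$ for a component $F$ of $\lfloor\Delta\rfloor$. Then $R$ has a projective contraction.

Every $\mathbb Q$-divisor trivial on $R$ is $\mathbb Q$-linearly equivalent to a pullback. Indeed, its restriction to $F^\nu$ is relatively semiample by the base point free theorem for surfaces, so (T3) and (T4) apply. By the cone theorem on $F^\nu$, the ray $R$ contains a curve of $-(K_X+\Delta)$-degree at most $4$.

**(T6) $F$-regular flips** ([HX]; see [HW2, Theorem 2.1]). Theorem C holds if $S^\nu$ with its different is globally $F$-regular over $Z$.

**(T7) $F$-adjunction on surfaces.** Let $(U,\Gamma+\Delta)$ be a plt surface with reduced part a prime divisor $\Gamma$. Suppose $U$ is projective and birational over $T$, and $-(K_U+\Gamma+\Delta)$ is nef over $T$. Assume one of the following.

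1. $\Gamma$ is nef over $T$.
2. $\Gamma$ is contracted, $(K_U+\Gamma+\Delta)\cdot\Gamma<0$, and $\Gamma$ with its different is globally $F$-regular.

Then the pair is purely globally $F$-regular over a neighbourhood of the image of $\Gamma$. This property passes to crepant models with effective boundary. Lowering the coefficient of $\Gamma$ gives a globally $F$-regular pair. Global $F$-regularity survives lowering the boundary and birational pushforward. See [HW1, Lemmas 2.2 and 3.3], [HW2, §2.2] and [HX, Proposition 2.11, Lemma 2.12].

**(T8) Special termination** ([Fu]; see [B+, §9]). In a sequence of flips of a $\mathbb Q$-factorial dlt threefold, the flipping curves are eventually disjoint from the reduced boundary. The proof needs the boundary components to be normal only up to universal homeomorphism, which is (T3).

## 3. Germs and their invariants

A *germ* consists of a plt pair $(X,S+B)$ and a small projective birational morphism $f\colon X\to Z$ to a normal affine threefold, such that:

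- $B$ is rational and $S=\lfloor S+B\rfloor$ is prime;
- the exceptional locus of $f$ is a curve lying over a single point $o$;
- $-S$ is $\mathbb Q$-Cartier and ample, and every divisor on $X$ is $\sim_{\mathbb Q,Z}$ a rational multiple of $S$;
- $K_X+S+B\sim_{\mathbb Q,Z}cS$ with $c>0$.

We shrink $Z$ around $o$ freely. A germ is *bad* if it has no flip. Flips are local on the base, so by (T5), Theorem C says that there are no bad germs.

Fix a germ and put
$$A=-(K_X+S+B),\qquad V=S^\nu,\qquad A_V=A|_V=-(K_V+\Delta).$$
Let $T$ be the normalization of $f(S)$. The fibre $f^{-1}(o)$ is connected and lies in $S$. By (T3), $T$ therefore has one point over $o$, which we also call $o$.

**Lemma 3.1** (cf. [HX, §3]). *There is a prime divisor $\Gamma$ over $V$, centred at $o\in T$, with the following property. Let $\mu\colon U\to V$ extract $\Gamma$, or be the identity if $\Gamma$ lies on $V$. Let $\Delta_U$ be the strict transform of $\Delta$ with $\Gamma$ omitted. Then for some $\Theta\ge0$, the pair $(U,\Gamma+\Delta_U+\Theta)$ is plt and $K_U+\Gamma+\Delta_U+\Theta\sim_{\mathbb Q,T}0$.*

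*Proof.* Take a log resolution $\sigma\colon W\to V$, with crepant boundary $\Delta_W$. Take $F\ge0$ supported over $o$ with $-F$ ample over $T$. Scale and perturb $F$ so that exactly one component $\Gamma$ of $\Delta_W+F$ has coefficient $1$, and all other coefficients are smaller. Add a general effective $\mathbb Q$-divisor in the ample class $\sigma^*A_V-F$, and push forward to $U$. ∎

Fix such a $\Gamma$, and let $a=a(\Gamma;V,\Delta)>0$.

Any set of curves of $U$ over $o$ can be contracted. By a *contraction* we mean a birational morphism $U\to\bar U$ over $T$ that does not contract $\Gamma$. Write $\bar\Delta$ and $\bar A$ for the pushforwards of $\Delta_U$ and $\mu^*A_V$. Then $\bar A$ is nef, and $(\bar U,\Gamma+\bar\Delta)$ is plt by Lemma 3.1. Let $\bar\delta$ be its different on $\Gamma$. We have
$$-(K_{\bar U}+\Gamma+\bar\Delta)=\bar A-a\Gamma ,$$
and this has positive degree on $\Gamma$. Hence $\Gamma\cong\mathbb P^1$ and
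$$\bar\chi:=2-\deg\bar\delta=\bar A\cdot\Gamma-a\Gamma^2>\bar A\cdot\Gamma\ge0. \tag{1}$$
The number $\bar A\cdot\Gamma$ does not decrease under further contraction. It is positive if $\Gamma$ lies on $V$, or if some curve meeting $\Gamma$ has been contracted.

For $s\ge0$, let $P_s$ be the positive part of the Zariski decomposition of $\mu^*A_V-s\Gamma$ over $T$. It is computed by successively contracting negative curves. The curve $\Gamma$ is never contracted, because $(\bar A-s\Gamma)\cdot\Gamma\ge0$. Put
$$g(s)=P_s\cdot\Gamma .$$
The negative part is convex in $s$ and does not contain $\Gamma$. So $g$ is concave on $[0,\infty)$. It is positive for $s>0$, and hence nondecreasing.

Let $U\to U_a$ be a contraction computing $P_a$. Let $\delta=\sum\delta_z z$ be its different, and put $\chi=2-\deg\delta=g(a)$. Our invariant is
$$Q=2c\int_0^a g(s)\,ds,\qquad\text{so that}\qquad 0<Q\le 2ca\chi. \tag{2}$$

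**Lemma 3.2.** *Every contraction satisfies $\bar\delta\le\delta$. If the germ is bad, then for every $z\in\Gamma$,*
$$\sum_{y\ne z}\delta_y\ge1,\qquad\text{equivalently}\qquad \delta_z\le1-\chi. \tag{3}$$

*Proof.* Let $\pi\colon U\to\bar U$ be a contraction. Since $P_a$ is nef,
$$\pi^*(\bar A-a\Gamma)\ge\pi^*\pi_*P_a\ge P_a .$$
The difference does not contain $\Gamma$, so restricting to $\Gamma$ gives $\bar\delta\le\delta$.

Suppose that $\sum_{y\neq z}\delta_y<1$ for some $z$. Then $(\mathbb P^1,z+\sum_{y\ne z}\delta_y y)$ is a plt log Fano curve. By $F$-adjunction to the point $z$, the pair $(\Gamma,\delta)$ is globally $F$-regular.

Now apply (T7) to $U_a$. The crepant boundary on $U$ is at least $\Gamma+\Delta_U$, so $(V,\Delta)$ is globally $F$-regular over $T$. The flip then exists by (T6). ∎

From now on $q\ge2$ is an integer with $qB$ integral. By (T2), the nonzero coefficients of $\Delta$ and $\delta$ are at least $1/q$. In particular, $\delta$ is supported on fewer than $2q$ points.

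## 4. An upper bound

**Proposition 4.1.** *Put $I=(2q)!$ and $C=2I^2$. A bad germ satisfies $ca\le C$. Consequently $Q\le2C\chi\le 2C$.*

*Proof.* We first control denominators. For a curve $G\subset V$, let $l_G$ be the integer given by (T2) for $X$ at the generic point of $G$. The coefficient of $G$ in $\Delta$ is at least $1-1/l_G$. Call a $\mathbb Q$-divisor on $\bar U$ *admissible* if it does not contain $\Gamma$ and its coefficient along each $G$ lies in $\frac1{l_G}\mathbb Z$.

For each $z\in\Gamma\subset\bar U$ there is a positive integer
$$\bar r(z)\le 1/(1-\bar\delta_z)$$
such that local intersection numbers at $z$ of admissible divisors with $\Gamma$ lie in $\frac1{\bar r(z)}\mathbb Z$. Indeed, let $l$ be the integer of (T2) at $z$. Since $\bar\delta_z<1$, at most one curve $G\neq\Gamma$ through $z$ has $l_G\ge2$. Take $\bar r(z)=l\,l_G$ if such a curve exists, and $\bar r(z)=l$ otherwise.

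Choose $z_0$ with $\delta_{z_0}$ maximal. By (3), $\delta$ has at least three points in its support. Hence for $z\ne z_0$ we have $2\delta_z+1/q<2$, so $\bar r(z)$ divides $I$. Put $\bar r=\bar r(z_0)$. By Lemma 3.2,
$$\bar r\chi\le1 .$$
The degree of an admissible divisor on $\Gamma$ lies in $\frac1{I\bar r}\mathbb Z$. So does $\Gamma^2$, because $\Gamma$ is linearly equivalent to a Weil divisor not containing it.

Let $D$ be the restriction to $V$ of a Weil divisor that is linearly equivalent to $-S$ and does not contain $S$. Then $A_V\equiv cD$, and $\mu^*D$ is an admissible divisor plus $\lambda\Gamma$ for some $\lambda\in\mathbb Q$. Let $b$ be a positive integer with $b\lambda\in\mathbb Z$. Then $b\mu^*D$ is linearly equivalent to an admissible divisor $L$. On every contraction, its pushforward satisfies
$$c\,(\bar L\cdot\Gamma)=b\,(\bar A\cdot\Gamma)<b\bar\chi. \tag{4}$$

*Suppose $\Gamma$ lies on $V$.* Take $b=l_\Gamma$, so that $ab\le1$. On $U_a$ we have $\bar L\cdot\Gamma\ge1/(I\bar r)$. Then (4) gives $c\le bI\bar r\chi\le bI$, so $ca\le I$.

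*Suppose $\Gamma$ is exceptional over $V$.* Write $r_U$ and $\chi_U$ for $\bar r$ and $\bar\chi$ when $\bar U=U$. Since $\mu^*D\cdot\Gamma=0$, we may take $b=-Ir_U\Gamma^2$. Then $L\cdot\Gamma=0$, and (1) gives
$$ab=Ir_U\chi_U .$$

If $U\to\bar U$ contracts one curve, meeting $\Gamma$ at $z\ne z_0$, then only the local intersection number at $z$ changes. So $\bar L\cdot\Gamma$ is a positive element of $\frac1I\mathbb Z$, and (4) gives
$$c\le bI\,(\bar A\cdot\Gamma). \tag{5}$$

There are now two cases.

*Case 1: some curve contracted by $U\to U_a$ meets $\Gamma$ away from $z_0$.* Contract this curve alone. Then $\bar A\cdot\Gamma$ is at most its value on $U_a$, which is less than $\chi$. By (5),
$$ca\le I^2r_U\chi\,\chi_U\le2I^2 .$$

*Case 2: there is no such curve.* Then the different on $U$ agrees with $\delta$ away from $z_0$. By (3), $\chi_U\le1/r_U$, so $ab\le I$.

The fibre of $U$ over $o$ is connected and contains the transform of a flipping curve. So it contains a curve other than $\Gamma$ that meets $\Gamma$, say at $z$. Contract this curve alone.

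- If $z\ne z_0$, then (5) gives $c\le2bI$.
- If $z=z_0$, then $\bar\delta$ still agrees with $\delta$ away from $z_0$. Hence $\bar\chi\le1/\bar r$, and (4) gives $c\le bI$.

In both cases $ca\le2I^2$. The bound on $Q$ follows from (2) and (3). ∎

## 5. Complements of bounded index

**Proposition 5.1.** *Consider a bad germ. Let $N$ be a multiple of $q$ such that $N(K_X+B)$ is Cartier on $X\setminus S$ and $N\chi\ge2q+2$. After shrinking $Z$, there is $B^+\ge B$ such that:*

1. *$N(K_X+S+B^+)\sim0$;*
2. *the different of $(X,S+B^+)$ on $V$ is lc, and $\Gamma$ is its only lc place;*
3. *$(X,S+B^+)$ is lc, and is plt away from $f^{-1}(o)$.*

*Proof.* We lift sections with the Frobenius trace, following Schwede's method [Sc]. The trace $\operatorname{Tr}^e$ acts on rational forms of top degree. It is birationally invariant and commutes with residues. It maps $\omega_X(S+p^eG)$ into $\omega_X(S+G)$ for every Weil divisor $G$.

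Choose a rational $3$-form $\omega$ with a simple pole along $S$, whose residue has a simple pole along $\Gamma$. Use $\omega$ and its successive residues to define the canonical divisors of $X$, of the models of $V$, and of $\Gamma$. Put $H=(N+1)A$ and $H_V=H|_V$. Since $NB$ is integral,
$$K_X+S+\lceil H\rceil=NA .$$

*Step 1: from $V$ to $X$.* The residues of sections of $\omega_X(S+\lceil nH\rceil)$ form a coherent sheaf on $S$, which agrees generically with $\omega_V(\lceil nH_V\rceil)$. Both sheaves are periodic in $n$ up to twisting by a Cartier multiple of $H$. So there is a function $h$ on $Z$, nonzero on $S$, that multiplies the second sheaf into the first for every $n$.

Serre vanishing gives $H^1(X,\omega_X(\lceil nH\rceil))=0$ for $n\gg0$. Taking $n=p^e$ and applying the trace, we obtain, for $e\gg0$,
$$\operatorname{Tr}^e\big(h\cdot H^0(V,\omega_V(\lceil p^eH_V\rceil))\big)\subset\operatorname{res}_S H^0(X,\omega_X(S+\lceil H\rceil)). \tag{6}$$

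*Step 2: from $\Gamma$ to $V$.* Let $\sigma\colon W\to V$ be a resolution dominating $U$, and let $P$ be the pullback of $P_a$. Then $P$ has no component along $\Gamma$, and
$$P\le\sigma^*A_V-a\Gamma,\qquad P|_\Gamma=-(K_\Gamma+\delta).$$

Choose $F\ge0$ exceptional over $T$, with $-F$ ample. Write $F+\operatorname{div}h=J+\gamma\Gamma$ with $\Gamma\not\subset\operatorname{Supp}J$. For small rational $\epsilon>0$ put
$$H'=(N+1)P-\epsilon J .$$
This divisor is ample over $T$. It is positive on $\Gamma$ because $\chi>0$. It is positive on every other exceptional curve because $P$ is nef and $-J\equiv-F+\gamma\Gamma$.

Also $H'\le\sigma^*H_V-a\Gamma-\epsilon\operatorname{div}h$. Hence for $e\gg0$,
$$H^0(W,\omega_W(\Gamma+\lceil p^eH'\rceil))\subset h\cdot H^0(V,\omega_V(\lceil p^eH_V\rceil)). \tag{7}$$

Put $\Lambda=\lfloor(N+1)P|_\Gamma\rfloor$. By Serre vanishing on $W$, the residues along $\Gamma$ of the left side of (7) include all of
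$$H^0\big(\Gamma,\omega_\Gamma(p^e\Lambda-\lfloor p^e\epsilon J|_\Gamma\rfloor)\big).$$
The curve $\mathbb P^1$ is globally $F$-regular. So for $\epsilon$ small and $e\gg0$, the trace maps this space onto $H^0(\Gamma,\omega_\Gamma(\Lambda))$.

Combining this with (6) and (7), every element of $H^0(\Gamma,\omega_\Gamma(\Lambda))$ is the double residue of $\varphi\omega$ for some $\varphi\in H^0(X,NA)$.

*Step 3: the complement.* We have
$$\deg(K_\Gamma+\Lambda)=2N-\deg\lceil(N+1)\delta\rceil\ge(N+1)\chi-2-2q\ge0 .$$
Choose a section whose zero divisor $G_0$ is reduced and disjoint from $\delta$, and lift it to $\varphi$. Put
$$B^+=B+\tfrac1N(\operatorname{div}\varphi+NA).$$
Then $N(K_X+S+B^+)=\operatorname{div}\varphi$, which proves assertion 1.

The crepant pullback to $U$ of the different is $\Gamma+\Delta_U^+$, where $\Delta_U^+\ge0$ does not contain $\Gamma$. Its different on $\Gamma$ is
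$$\tfrac1N\big(G_0+\lceil(N+1)\delta\rceil\big).$$
All its coefficients are less than $1$, by (3) and $(N+1)\chi>2$. So $(U,\Gamma+\Delta_U^+)$ is plt near $\Gamma$. By connectedness it is plt near the whole fibre over $o$. This proves assertion 2.

Apply (T3)(2) to the boundaries $(1-\theta)B+\theta B^+$, and let $\theta$ increase to $1$. This shows that $(X,S+B^+)$ is lc near $S$. Applied to $B^+$ itself, (T3)(2) shows that the pair is plt near $S\setminus f^{-1}(o)$.

Finally, add to $\varphi$ a general section of $NA-S$. This changes nothing on $V$. These sections form a very ample system on $X\setminus S$, which is open in the affine variety $Z$. A general member is transverse to $B$ where $(X,B)$ is log smooth. It contains none of the finitely many curves where $(X,B)$ is not log smooth. So $(X\setminus S,B^+)$ is klt outside a finite set, which we remove by shrinking $Z$. ∎

## 6. From one bad germ to the next

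Keep the bad germ and the complement of Proposition 5.1. We use the same letters for divisors and their strict transforms.

**Lemma 6.1.** *There is a projective birational morphism $\pi\colon Y\to X$, with $Y$ $\mathbb Q$-factorial and a single exceptional divisor $E$, such that:*

1. *$E$ lies over $o$, and $K_Y+S+E+B^+=\pi^*(K_X+S+B^+)$;*
2. *$S\cap E=\Gamma$, and the normalization of $S\subset Y$ is $U$;*
3. *every lc place of $(Y,S+E+B^+)$ other than $S$ and $E$ has centre $\Gamma$.*

*Proof.* Take a log resolution $W\to X$ of $(X,S+B^+)$, with exceptional divisors $F_j$. Some $F_j$ are lc places, because the different is not klt. These lie over $o$, so they satisfy $\operatorname{ord}_{F_j}S>0$.

Choose $F=\sum f_jF_j$ with all $f_j>0$ and $-F$ ample over $X$. Perturb it so that, among the lc places $F_j$, the ratio $\operatorname{ord}_{F_j}(S)/f_j$ attains its minimum $\lambda$ at exactly one divisor $E$. Let $G$ be the pushforward of a general ample $\mathbb Q$-divisor $\sim_{\mathbb Q,X}-F$. For small $\epsilon>0$, the pair
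$$(X,(1-\epsilon)S+B^++\epsilon\lambda G)$$
is lc, and $E$ is its only lc place.

By (T3)(3) and the negativity lemma, we can contract all the other $F_j$. This gives $Y$ satisfying assertion 1, with $(Y,E+(1-\epsilon)S+B^+)$ plt. In particular, all lc centres of $(Y,S+E+B^+)$ other than $E$ lie in $S$.

The intersection $S\cap E$ is nonempty and of pure dimension one. Each of its components gives an lc place of the different on $V$. This proves assertion 2.

Suppose some lc centre in $S$ does not contain $\Gamma$. Add a small multiple of a Cartier divisor that contains this centre but not $\Gamma$. Then lower the coefficient of $E$ by a much smaller amount. The resulting pair is not lc along the centre, while its different on $U$ is klt. This contradicts (T3)(2). ∎

Write $A$ also for $\pi^*A$. Put $\pi^*S=S+\beta E$, where $\beta>0$. By (T2), $E|_U=\Gamma/m$ for a positive integer $m$. Restricting to $U$ shows that $a(E;X,S+B)=ma$. Hence, up to $\mathbb Q$-linear equivalence over $Z$,
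$$A=-cS-c\beta E,\qquad K_Y+S+E+B=-(A-maE)=cS+c'E, \tag{8}$$
where $c'=c\beta+ma$.

Call $Y_i$ a *model* if it is $\mathbb Q$-factorial, projective over $Z$, and isomorphic to $Y$ in codimension one and at the generic point of $\Gamma$. All the pairs $(Y_i,S+E+B^+)$ are crepant to each other, so assertion 3 of Lemma 6.1 holds on each of them. Every model therefore has the following properties.

**(M1)** $S\cap E=\Gamma$ and $E|_{S^\nu}=\Gamma/m$. In particular $E\cdot\Gamma<0$. The restriction $S|_{E^\nu}$ is a positive multiple of $\Gamma$.

**(M2)** Lowering the coefficient of either $S$ or $E$ in $S+E+B^+$ gives a plt pair.

**(M3)** The differents of $S+E+B^+$ on $S^\nu$ and $E^\nu$ are plt, with reduced part $\Gamma$.

We need one more property.

**(M4)** The two differents of $S+E+B$ on $\Gamma$, computed through $S^\nu$ and through $E^\nu$, agree.

To see this, apply (T2) at the generic point of $\Gamma$. A logarithmic form on $\mathbb P^1$ with two poles has opposite residues at them. So the two iterated residues of a logarithmic $3$-form agree up to sign, and they define the same different.

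**Proposition 6.2.** *There is a model $Y'$ on which $S$ is nef, and a small contraction $Y'\to Z'$ of curves that lie in $E$ and are disjoint from $S$, such that $(Y',E+B)$ is a bad germ near some point $o'\in Z'$. Its constant is $c'$. Moreover, $Y'$ is reached from $Y$ by flips of type (a) below, and $Y'\setminus(S\cup E)=X\setminus S$.*

*Proof.* The classes $S$ and $E$ form a basis of $N^1(Y_i/Z)$ on every model. Follow the path
$$A\longrightarrow-E\longrightarrow S\longrightarrow E$$
made of three straight segments. The classes just after $A$ are ample on $Y$.

Suppose we have reached a model $Y_i$ whose ample cone contains part of the path. The exceptional divisor $E$ is never nef, so the path leaves this cone at a class $H$ before reaching $E$. Let $R$ be the extremal ray with $H\cdot R=0$. The possibilities are as follows.

| Type | Position of $H$ | $S\cdot R$ | $E\cdot R$ | Plt boundary with $(K+\text{boundary})\cdot R<0$ |
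|---|---|---|---|---|
| (a) | between $A$ and $-E$ | $<0$ | $>0$ | $S+(1-\epsilon)E+B^+$ |
| (b) | $-E$ | $<0$ | $0$ | $S+(1-\epsilon)E+B$ |
| (c) | between $-E$ and $S$ | $<0$ | $<0$ | $S+(1-\epsilon)E+B$ |
| (d) | $S$ | $0$ | $<0$ | $E+(1-\epsilon)S+B$ |
| (e) | between $S$ and $E$ | $>0$ | $<0$ | $E+(1-\epsilon)S+B^+$ |

By (T5), $R$ has a contraction $Y_i\to Z_i$. If this contracts $E$, we are in case (d) or (e). Then $Z_i\to Z$ is small, and $H$ descends to an ample positive multiple of $S$. So $Z_i$ would be the flip of our bad germ.

Hence $Y_i\to Z_i$ is always small. Whenever its flip exists, the classes just after $H$ are ample on the flip. We go through the five types.

*Type (a).* The curve $\Gamma$ is not contracted, because $E\cdot\Gamma<0$. It meets every contracted curve. By (M3), (T7)(1) and (T6), the flip exists, and it is a model $Y_{i+1}$.

The flipped curves lie in $E$. By (M1), none of them lies in $S$, and no flipping curve lies in $E$. We therefore get birational morphisms
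$$S_i^\nu\to S_{i+1}^\nu,\qquad E_{i+1}^\nu\to E_i^\nu. \tag{9}$$
The first contracts a curve, so type (a) occurs only finitely often.

*Type (b).* When $-E$ is nef, $\Gamma$ is the only curve of $S$ over $o$. Otherwise, by connectedness, another such curve would meet $\Gamma$ and have positive degree on $E$. Since $E\cdot\Gamma<0$, type (b) does not occur.

*Type (c).* Here $-E$ is ample on $Y_i$, and exactly $\Gamma$ is contracted. We use the pencil construction of [HW2, §1.1].

Near the image of $\Gamma$ in $Z_i$ there is a rational function with divisor $n_1S-n_2E$, where $n_1,n_2>0$. It defines a morphism to $\mathbb P^1$ away from that point. Its normalized graph gives a small projective modification $Y^\dagger\to Z_i$. On $Y^\dagger$, the divisor $S$ is ample over $Z_i$ and disjoint from $E$.

Since $\Gamma$ was the only curve of $S$ over $o$, the divisor $S$ is nef on $Y^\dagger$ over $Z$, and its exceptional locus is disjoint from $S$. By (T4) it is semiample. Its ample model contracts $E$, so it is the flip of our germ. Hence type (c) does not occur either.

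*Type (e).* If $\Gamma$ were contracted, then $\Gamma^2>0$ on $E^\nu$, and $E$ would be contracted. So $\Gamma$ is not contracted. The argument for type (a) now applies with $S$ and $E$ exchanged. The flip exists and is a model, and the Picard number of $E^\nu$ drops. So type (e) also occurs only finitely often.

*Type (d).* This occurs at most once. If $\Gamma$ were contracted, then $(S|_{E^\nu})^2=0$, and $E$ would be contracted. So the contracted curves lie in $E$ and are disjoint from $S$.

If this flip existed, it would be a model, and the process could always be continued. That is impossible, since each type occurs finitely often. Hence type (d) occurs, and its flip fails to exist over some point $o'$. By (8) and (M2), this is a bad germ with constant $c'$.

The flips of type (a) change nothing outside $S\cup E$, which gives the last assertion. ∎

## 7. The invariant increases

Choose any $\Gamma'$ as in Lemma 3.1 for the new germ. Denote the resulting data by $a'$, $g'$ and $Q'$.

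**Proposition 7.1.** *We have $a'\ge1/N$ and*
$$Q'\ge\Big(1+\frac a{c'}\Big)Q .$$

*Proof.* Let $E'$ be the normalization of $E\subset Y'$. It is a projective surface, and the centre of $\Gamma'$ on it is disjoint from $\Gamma$.

The different of $S+E+B^+$ on $E'$ is klt away from $\Gamma$, and $N$ times its log canonical divisor is Cartier. So the log discrepancy of $\Gamma'$ for this pair is a positive multiple of $1/N$. Since $B\le B^+$, we get $a'\ge1/N$.

For the second inequality we compare both invariants with one volume on $E$.

*Step 1: comparison with $Q$.* Put $A_t=A-tE$ for $0\le t\le ma$. Each $A_t$ is nef on one of the models reached by flips of type (a). On that model put
$$u(t)=A_t^2\cdot E .$$
At a wall, $A_t$ is pulled back from the base of the flip. So $u$ is well defined, continuous and piecewise polynomial. Also $u(0)=0$, since $E$ is exceptional over $X$.

The morphisms $S_i^\nu\to S^\nu_{i+1}$ performed before time $t$ contract curves on which $A_t$ is non-positive. They therefore compute the Zariski decomposition of $A_t|_U=\mu^*A_V-(t/m)\Gamma$. Hence
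$$A_t\cdot S\cdot E=\tfrac1m\,g(t/m).$$

By (8), $A_t\equiv-cS-(c\beta+t)E$. Between walls, $\frac{du}{dt}=-2A_t\cdot E^2$. Thus
$$u=-\frac cm\,g(t/m)+\frac{c\beta+t}2\,\frac{du}{dt},$$
that is,
$$\frac d{dt}\,\frac{u}{(c\beta+t)^2}=\frac{2c\,g(t/m)}{m(c\beta+t)^3}.$$
Integrating from $0$ to $ma$, with $t=ms$, gives
$$c'u(ma)=2c\int_0^a g(s)\Big(1-\frac{m(a-s)}{c'}\Big)^{-3}ds\ \ge\ 2c\int_0^a g(s)\Big(1+\frac{3(a-s)}{c'}\Big)ds .$$

Since $g$ is concave and nonnegative, $\int_0^xg\ge(x/a)^2\int_0^ag$ for $0\le x\le a$. Integrating in $x$ gives $\int_0^a(a-s)g(s)\,ds\ge\frac a3\int_0^ag$. Therefore
$$c'u(ma)\ge(1+a/c')\,Q. \tag{10}$$

*Step 2: a bound on orders of vanishing along $\Gamma'$.* Let $Y_*$ be one of the above models on which $A_{ma}=-(K+S+E+B)$ is nef, and let $E_*$ be the normalization of $E$ on it. By (9) there is a morphism $E'\to E_*$. Let $P$ be the pullback of $A_{ma}|_{E_*}$. Then $P$ is nef, $P^2=u(ma)>0$, and $P\cdot\Gamma=\chi$.

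Let $\Gamma+\Delta'$ be the different of $S+E+B$ on $E'$. The divisor $A_{ma}$ is non-positive on the flipped curves of every flip between $Y_*$ and $Y'$. So the negativity lemma gives
$$-(K_{E'}+\Gamma+\Delta')=P+F,$$
with $F\ge0$ exceptional over $E_*$. By (M4), applied on $Y_*$, the different of $\Gamma+\Delta'+F$ on $\Gamma$ is $\delta$.

We claim that every effective $\Theta\sim_{\mathbb Q}P$ satisfies
$$\operatorname{ord}_{\Gamma'}(\Theta+F)\le a'. \tag{11}$$

Suppose not. Write $\Theta=\Theta_0+\gamma\Gamma$ with $\Gamma\not\subset\operatorname{Supp}\Theta_0$. For $\theta<1$ close to $1$, the pair
$$(E',\ \Gamma+\Delta'+F+\theta\Theta_0)$$
is not klt at the centre of $\Gamma'$. The negative of its log canonical class is $(1-\theta)P+\theta\gamma\Gamma$. This is nef and big, because $S$ is nef on $Y'$ and so $\Gamma$ is nef on $E'$.

By connectedness, the non-klt locus joins $\Gamma$ to the centre of $\Gamma'$. So another curve of coefficient at least $1$ meets $\Gamma$, say at $z$. The different of this pair on $\Gamma$ is at least $\delta$, and its coefficient at $z$ is at least $1$. By (3), its degree is at least $2$. But its degree is at most $2-(1-\theta)\chi<2$. This proves (11).

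*Step 3: comparison with $Q'$.* Take $n$ large and divisible. View $H^0(E',nP)$ as a space of sections of $-n(K_{E'}+\Delta')$ near the fibre over $o'$. Filter it by the order of vanishing $j$ along $\Gamma'$. By (11), only $0\le j\le na'$ occur.

A section of order at least $j$ vanishes on $n$ times the negative part of the Zariski decomposition defining $g'(j/n)$. So the $j$-th graded piece embeds in the sections of a line bundle on $\Gamma'\cong\mathbb P^1$ of degree at most $ng'(j/n)$. Thus
$$h^0(E',nP)\le\sum_{0\le j\le na'}\big(ng'(j/n)+1\big).$$
Letting $n\to\infty$ gives $P^2\le2\int_0^{a'}g'(s)\,ds$. Hence $c'u(ma)\le Q'$, and (10) finishes the proof. ∎

## 8. Proof of Theorem C

Suppose there is a bad germ $(X,S+B)$. Choose $\Gamma$ as in Lemma 3.1, and let $Q_0>0$ be the resulting invariant. Fix $q$ and $C$ as above. Fix a multiple $N$ of $q$ such that $N(K_X+B)$ is Cartier on $X\setminus S$ and
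$$\frac{NQ_0}{2C}\ge2q+2 .$$

We construct bad germs with invariants $Q_n\ge Q_0$ by induction. Given the $n$-th germ, Proposition 4.1 gives $\chi_n\ge Q_0/(2C)$. So Proposition 5.1 applies with this same $N$.

Proposition 6.2 then produces the next bad germ. Its fractional boundary is a strict transform of $B$, and the complement of its reduced boundary is open in $X\setminus S$. So $q$ and $N$ remain valid for it.

Propositions 7.1 and 4.1 give
$$Q_{n+1}\ge\Big(1+\frac{a_n}{c_{n+1}}\Big)Q_n,\qquad a_{n+1}\ge\frac1N,\qquad c_{n+1}\le CN .$$
Thus for all $n\ge1$,
$$Q_{n+1}\ge\Big(1+\frac1{CN^2}\Big)Q_n .$$
This contradicts $Q_n\le2C$. ∎

## 9. Proofs of Theorems A and B

The deduction from pl-flips follows Birkar's argument [Bi1]. We include it to show that it needs no assumption on $p$.

Call a negative extremal ray of a $\mathbb Q$-factorial dlt pair a *pl-ray* if it is negative on a component of the reduced boundary. All pairs below are relatively pseudo-effective. So a pl-ray can be contracted by (T5). If the contraction is small, it can be flipped by Theorem C, after perturbing the boundary. Any sequence of such steps terminates by (T8).

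### Proof of Theorem B

Choose a log resolution $W\to X$. Let $\Delta_0$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. We may assume that $K_W+\Delta_0\equiv_ZM\ge0$, and that $\Delta_0+M$ has simple normal crossings support.

For real $t\ge0$, let $\Delta_t$ be $\Delta_0+tM$ with its coefficients truncated at $1$. This is piecewise linear in $t$, with rational break points $0=t_0<\dots<t_r$, and constant for $t\geq t_r$. On $[t_j,t_{j+1}]$,
$$\Delta_t=\Delta_{t_j}+(t-t_j)M',\qquad K_W+\Delta_t\equiv_Z(1+t)M'+M''. \tag{12}$$
Here $M'$ is the part of $M$ outside $\lfloor\Delta_{t_j}\rfloor$, and $M''\ge0$ is supported in $\lfloor\Delta_{t_j}\rfloor\cap\operatorname{Supp}M$.

Let $Y$ be $\mathbb Q$-factorial, projective over $Z$ and birational to $W$. Let $\Delta_t^Y$ be the strict transform of $\Delta_t$ plus all divisors of $Y$ that are exceptional over $W$. Since $(W,\Delta_t)$ is lc, the relations (12) persist on $Y$ after adding to $M''$ an effective combination of these new divisors.

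Call $Y$ a *$t$-model* if $(Y,\Delta^Y_t)$ is dlt, $K_Y+\Delta_t^Y$ is nef over $Z$, and $W\dashrightarrow Y$ contracts only components of $M$. Call it *minimal* if in addition
$$a(F;W,\Delta_t)<a(F;Y,\Delta^Y_t)$$
for every prime divisor $F\subset W$ contracted on $Y$.

At $t=t_r$ all negative extremal rays are pl-rays. So a minimal $t_r$-model exists.

*Lowering $t$.* Let $Y$ be a $t$-model, and let $t_j\le s<t\le t_{j+1}$. An extremal ray negative for $K_Y+\Delta_s^Y$ is positive on $M'$. By (12) it is negative on $M''$, so it is a pl-ray.

By (T5), such a ray contains a curve on which $-(K_Y+\Delta^Y_{t_j})$ has degree in $(0,4]$. These degrees lie in a finite set, and the degrees of $M'$ lie in a discrete set. So the nef threshold is attained on such a ray.

We can therefore run the $(K_Y+\Delta_s^Y)$-MMP with scaling of $M'$. It consists of pl-steps and ends with an $s$-model. Log discrepancies do not decrease, and they strictly increase for contracted divisors.

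*The limit.* Let $\tau$ be the infimum of those $t$ that have a minimal $t$-model. We show that $\tau$ has one too.

Otherwise, take $\tau_k\downarrow\tau$ with minimal $\tau_k$-models $Y_k$, and lower them to $\tau$-models $Y_k'$. After passing to a subsequence, all the $Y_k'$ contract the same divisors of $W$. By the negativity lemma, the pairs $(Y_k',\Delta_\tau^{Y'_k})$ are then crepant to one another. For every prime divisor $F\subset W$,
$$a(F;W,\Delta_{\tau_k})\le a(F;Y_k,\Delta^{Y_k}_{\tau_k})\le a(F;Y_k,\Delta^{Y_k}_\tau)\le a(F;Y_1',\Delta^{Y'_1}_\tau).$$

Let $k\to\infty$. On a common log resolution $W'$ of $W$ and $Y_1'$, the divisor $K_{W'}+\Delta_\tau^{W'}$ is then the pullback of $K_{Y_1'}+\Delta_\tau^{Y'_1}$ plus an effective divisor $J$ that is exceptional over $Y_1'$.

Raise the boundary coefficients along $J$ to $1$, and run an MMP over $Y_1'$. It consists of pl-steps, and by the negativity lemma it contracts exactly the components of $J$. Its output is a minimal $\tau$-model.

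If $\tau>0$, the finitely many strict inequalities defining minimality persist for $s$ slightly below $\tau$. Lowering $\tau$ to $s$ would then give a minimal $s$-model. Hence $\tau=0$.

*Conclusion.* Let $Y$ be a minimal $0$-model. The negativity lemma over $X$ gives
$$a(F;Y,\Delta_0^Y)\ge a(F;X,\Delta)>0$$
for every divisor $F$ over $X$. So $\Delta_0^Y$ has no component of coefficient $1$, and no divisor of $Y$ is exceptional over $X$. Thus $Y$ is a log minimal model of $(X,\Delta)$ over $Z$. If $X$ is smooth and $\Delta=0$, these inequalities and minimality show that $Y$ is terminal. ∎

### Proof of Theorem A

Perturb $\Delta$ so that it is rational and $(X,\Delta)$ is klt. Since $f$ is birational, Theorem B gives a log minimal model $Y$ over $Z$. Since $f$ is small, so are $Y\to Z$ and $X\dashrightarrow Y$.

Both $X$ and $Y$ are $\mathbb Q$-factorial, so strict transform identifies $N^1(X/Z)$ with $N^1(Y/Z)$. This space is one-dimensional, and the class of $K_Y+\Delta_Y$ in it is nef and nonzero. Hence it is ample, and $Y\to Z$ is the flip. ∎
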